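\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\QM}{\mathcal{QM}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\eps}{\varepsilon}

\title{Quasimaps to complete intersections and terminal singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the spaces of quasimaps from $\BP^1$ to an arbitrary smooth
complete intersection of low degree have terminal, hence rational,
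singularities in all degrees. For a hypersurface of degree $d$ in $\BP^{n-1}$
the condition is $n\geq d^2+2d$, while $n\geq d^2$ is necessary. For spaces of
rational curves this replaces an exponential bound by an asymptotically optimal
one.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to extend the theorem on rational singularities of
quasimaps' spaces from flag varieties to all smooth complete intersections, in
an asymptotically optimal range of degrees.

\subsection{Quasimaps}
We work over $\BC$. Let $X\subset\BP^{n-1}$ be a smooth complete intersection,
given by forms $f_1,\ldots,f_c$ of degrees $d_1,\ldots,d_c\geq2$. Put
$$
D=\sum_i d_i,\qquad E=\sum_i d_i^2,\qquad D'=D+\sum_{i:\ d_i<\max_j d_j}d_i .
$$
Thus $D'<2D$, and $D'=D$ when all the degrees are equal.

A {\em quasimap} of degree $e$ from $\BP^1$ to $X$ is a nonzero vector $x(t)$ of
$n$ polynomials of degree at most $e$, taken up to a scalar, such that
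$f_i(x(t))=0$ for all $i$. These identities define a closed subscheme
$\QM^e\subset\BP^{n(e+1)-1}$ of expected dimension $(n-D)e+n-c-1$. It contains
the scheme $\Mor^e(\BP^1,X)$ of morphisms of degree $e$ as an open subscheme.

Braverman and Finkelberg proved that the corresponding reduced spaces for flag
varieties have rational singularities. This was done in~\cite{bf11} for simply
laced groups, and in~\cite{bf14} for the remaining groups and for twisted
quasimaps. It is the geometric input of their semiinfinite Borel--Weil--Bott
theorem~\cite{bf12,bf14}, and of their description of the $K$-theoretic
$J$-function by functions on zastava spaces. Their proof computes discrepancies
on the Kontsevich space, which is smooth because flag varieties are convex. No
such resolution is available for complete intersections, where
$\Mor^e(\BP^1,X)$ may itself be singular. Our main result shows that the
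conclusion holds nevertheless.

\begin{Thm}\label{main}
Suppose that
\begin{equation}\label{range}
n\geq E+D+D'.
\end{equation}
Then for every smooth $X$ and every $e\geq0$, the scheme $\QM^e$ is an integral
Fano complete intersection of the expected dimension with terminal
singularities. In particular, it has rational singularities.
\end{Thm}

Condition~\eqref{range} holds if $n\geq\sum d_i(d_i+3)$. For a hypersurface of
degree $d$ it reads $n\geq d^2+2d$.

\begin{Cor}\label{mor}
Under~\eqref{range}, for every $e\geq1$ the scheme $\Mor^e(\BP^1,X)$ and the
stack $\mathcal M_{0,0}(X,e)$ are integral local complete intersections of the
expected dimension with terminal singularities. In particular, this holds for
the Fano scheme of lines on $X$.
\end{Cor}

The quadratic term of~\eqref{range} cannot be lowered. If $D<n<E$, then even
rationality of the singularities fails for {\em every} $X$ and all large $e$
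(Proposition~\ref{sharp}). Corollary~\ref{mor} fails for an explicit
hypersurface when $n<d^2-2d+4$ (Proposition~\ref{sharpmor}). We do not
determine the exact threshold: the range $E\leq n<E+D+D'$ remains open.

\subsection{Rational curves on hypersurfaces}
Starr~\cite{st} proved that the Kontsevich stack of degree $e$ rational curves
on a {\em general} hypersurface has canonical singularities when $d+e<n$.
Arbitrary smooth hypersurfaces have been studied by the circle method.
Irreducibility and the expected dimension were obtained in~\cite{bv,bs}, and
for complete intersections in~\cite{bvy}, with $n$ exponential in the degrees.
Hase-Liu~\cite{hl} recently brought the underlying point count for
hypersurfaces into the quadratic range $n>2d(d-1)$.

Singularities are harder to reach by this method, since all jet schemes must be
counted. Glas~\cite{gl} obtained canonical singularities, and Glas and
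Hase-Liu~\cite{ghl} terminal ones. The latter is the closest earlier result. In
genus zero, for $e\geq d\geq3$, it requires
$$
n\geq2^{d-2}(d-1)(4d^2-4d+3).
$$
For quartics this is $n\geq612$, where Corollary~\ref{mor} requires $n\geq24$.
On the other hand, \cite{ghl} also treats curves of positive genus, which we do
not.

The number $E$ is familiar from the work of de Jong and Starr on rational simple
connectedness~\cite{djs}, and from the computation of the $K$-theoretic
$J$-function of $X$ by Givental and Tonita~\cite{gt}.

\subsection{Jet schemes and Borel--Weil--Bott}
Ishii, Sannai and Watanabe~\cite{isw} proved that all jet schemes of the cone
over a very general hypersurface have rational singularities if $n\geq d^2$.
They expected the same for the Fermat hypersurface. In Section~\ref{appl} we
show that these jet schemes are terminal for all smooth hypersurfaces with
$n\geq d^2+2d$. More generally, we treat inhomogeneous systems whose leading
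forms have a singular locus of large codimension. We also deduce analogues of
the Borel--Weil--Bott theorem and of the character formula for zastava spaces.

\subsection{The method}\label{method}
Take the smallest $e$ for which the theorem fails, and let $B$ be the
non-terminal locus in the affine cone over $\QM^e$. We estimate $\dim B$ in two
ways.

A linear section argument shows that $\dim B$ is at least about $(n-E)e+n$.
This step adapts the bound of de Fernex, Ein and Musta\c{t}\u{a} for log
canonical thresholds of cones~\cite{dfem}.

In the other direction, we degenerate $\BP^1$ to a nodal curve, and find that no
free curve can break off from a point of $B$. Convex weight degenerations of
this kind appear in~\cite{ss,hl}. Hence $B$ carries a family of obstruction
covectors. The main point is that fixing a covector in a family of dimension
about $Dm$ allows us to lower the degree by $m$. This combines a Wronskian
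argument, as in the theory of Weierstrass points, with a form of bend-and-break.
It gives $\dim B<D'e+n$, and the two estimates are incompatible.

\section{Setup and notations}

\subsection{The schemes $Z^e$}\label{Ze}
Let $U=\BC^n$, and let $\hX\subset U$ be the cone over $X$. The differentials
$df_1,\ldots,df_c$ are linearly independent at every nonzero point of $\hX$. Let
$V_e$ be the space of $U$-valued polynomials $x(t)=\sum_{a=0}^ex_at^a$. Define
forms $F_{i,b}$ of degree $d_i$ by
$$
f_i(x(t))=\sum_bF_{i,b}(x)\,t^b .
$$
The notation is compatible with the inclusions $V_k\subset V_e$. On $V_e$ we have
$F_{i,b}=0$ for $b>d_ie$, and $F_{i,d_ie}(x)=f_i(x_e)$.

Let $Z^e\subset V_e$ be the scheme given by the $De+c$ equations $F_{i,b}=0$,
$0\leq b\leq d_ie$. It is the affine cone over $\QM^e$, and $Z^e\cap V_k=Z^k$ for
$k\leq e$. It is preserved by dilations and by the substitutions
$t\mapsto\lambda t+\mu$, $\lambda\ne0$. The number of variables minus the sum of
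the degrees of the equations is
$$
\iota_e=n(e+1)-\sum_id_i(d_ie+1)=(n-E)e+n-D .
$$

\subsection{Covectors}\label{cov}
Fix $k\geq1$. For $x\in V_k$ consider the linear map
$$
\partial_x\colon V_{k-1}\to\bigoplus_i\BC[t]_{<d_ik},\qquad
h\mapsto\bigl(df_i(x(t))\,h(t)\bigr)_i .
$$
It is the differential of $(F_{i,b})_{b<d_ik}$ with respect to
$x_0,\ldots,x_{k-1}$. For a morphism $\BP^1\to X$ of degree $k$, its surjectivity
means that the curve is free.

Let $A=\bigoplus_i(\BC[t]_{<d_ik})^*$. Grouping the indices $i$ with $d_i=\delta$,
we write $A=\bigoplus_\delta A^\delta$ and $\alpha=\sum_\delta\alpha^\delta$. Then
$\dim A^\delta=D_\delta k$, where $D_\delta=\sum_{d_i=\delta}d_i$.

For $\alpha=(\alpha_i)\in A$ and $p\in\BC$ put
$$
\alpha_{i,b}(p)=\alpha_i\bigl((t-p)^{d_ik-1-b}\bigr),\qquad0\leq b<d_ik .
$$
For $0\leq l<k$ define a polynomial function on $V_l$ by
$$
P_l^{\alpha,p}=\sum_i\sum_{b=0}^{d_il}\alpha_{i,b}(p)\,F_{i,b}.
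$$
Its critical points are always understood as critical points on $V_l$.

\begin{Lem}\label{crit}
Let $x\in Z^k$ be nonzero and divisible by $(t-p)^{k-l}$, where $0\leq l<k$. If
$\alpha\circ\partial_x=0$, then $P_l^{\alpha,p}$ has a critical point in
$Z^l\setminus\{0\}$.
\end{Lem}

\begin{proof}
For $y\in V_l$ put $\hat y=\sum_ay_a(t-p)^{k-a}$. Then
$f_i(\hat y)=\sum_bF_{i,b}(y)(t-p)^{d_ik-b}$. Hence $x=\hat y$ for some nonzero
$y\in Z^l$. Moreover, identically on $V_l$,
$$
P_l^{\alpha,p}(y)=\sum_i\alpha_i\bigl(f_i(\hat y)/(t-p)\bigr).
$$
The derivative of this function at our point in a direction $h\in V_l$ is
$\alpha\circ\partial_x\bigl(\hat h/(t-p)\bigr)=0$.
\end{proof}

\subsection{Terminal singularities}\label{facts}
Terminal schemes are normal by definition. We use the following known results.
\begin{enumerate}
\item[(T1)] If an effective Cartier divisor on a scheme of finite type is
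terminal, then the scheme is terminal in a neighbourhood of the divisor
\cite[VI.5.3]{na}.
\item[(T2)] The source of a smooth morphism is terminal near a point if and only
if the target is terminal near its image \cite[2.15]{ko}.
\item[(T3)] On a terminal (resp.\ canonical) variety, a general member of a base
point free linear system is terminal (resp.\ canonical) \cite[5.17]{km}. Hence
the same holds for a general fiber of a morphism.
\item[(T4)] If $Y$ is a projectively normal terminal variety with
$\omega_Y\simeq\CO(-r)$ and $r\geq2$, then the affine cone over $Y$ is terminal
\cite[3.1]{ko}.
\item[(T5)] Terminal singularities are rational. Gorenstein singularities are
rational if and only if they are canonical \cite[5.22, 5.24]{km}.
\end{enumerate}

Let $Z$ be the scheme given by $R$ equations in an affine space. We call $Z$
{\em good} at a point $x\in Z$ if near $x$ it has codimension $R$ and is
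terminal. The remaining points form a closed subset, the {\em bad locus}. We
call $Z$ good if this subset is empty.

If adding more equations produces a scheme which is good at $x$, then $Z$ is good
at $x$. Indeed, all the equations form a regular sequence at $x$, and (T1)
applies repeatedly. If the equations are homogeneous, the bad locus is a cone. In
that case $Z$ is good as soon as it is good at the origin.

\section{Geometric properties of quasimaps}

\subsection{A lower bound for the bad locus}
The first step applies to any system of forms.

\begin{Lem}\label{lower}
Let $Z\subset\BA^\nu$ be given by $R$ forms of positive degrees $m_1,\ldots,m_R$,
and put $\iota=\nu-\sum m_j$. If the bad locus $B$ of $Z$ is nonempty, then
$\dim B\geq\iota-1$.
\end{Lem}

\begin{proof}
Suppose that $r=\dim B\leq\iota-2$. Let $L$ be a general linear subspace of
codimension $r$. Then $B\cap L=\{0\}$. Linear forms have no common zero on
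$Z\setminus B$. So by (T3), the scheme $(Z\cap L)\setminus\{0\}$ is terminal of
pure dimension $\nu-R-r$.

We have $\nu-R-r\geq\iota-r\geq2$. Therefore $Z\cap L$ is a normal complete
intersection. It is the cone over a projective variety $Y$, which is terminal by
(T2), and $\omega_Y\simeq\CO(r-\iota)$. By (T4), $Z\cap L$ is good at the origin.
Hence so is $Z$, and $B$ is empty, a contradiction.
\end{proof}

\subsection{Breaking the source}\label{break}
From here until Section~\ref{end} we fix $e\geq1$ and assume that
$Z^0,\ldots,Z^{e-1}$ are good, while $Z^e$ is not. Let $B$ be the bad locus of
$Z^e$. For $0\leq k\leq e$ put
$$
B_k=B\cap V_k\subset Z^k,\qquad b_k=\dim B_k .
$$
Each $B_k$ is a closed cone, stable under the substitutions
$t\mapsto\lambda t+\mu$.

\begin{Lem}\label{nonfree}
Let $1\leq k\leq e$ and $x\in B_k$. Then the map $\partial_x$ of
Section~\ref{cov} is not surjective.
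\end{Lem}

\begin{proof}
Write $a_+=\max(a,0)$. For $z\in V_e$ and $\tau\ne0$ put
$$
\tau\cdot z=\sum_a\tau^{(a-k)_+}z_at^a,\qquad
F^\tau_{i,b}(z)=\tau^{-(b-d_ik)_+}F_{i,b}(\tau\cdot z).
$$
A monomial of $F_{i,b}$ is a product of coordinates of
$z_{a_1},\ldots,z_{a_{d_i}}$ with $\sum a_j=b$. We have
$\sum(a_j-k)_+\geq(b-d_ik)_+$, with equality exactly when all $a_j\leq k$ or all
$a_j\geq k$. So the $F^\tau_{i,b}$ are polynomial in $\tau$. They define a scheme
$\CZ\subset V_e\times\BA^1$, whose part $\tau\ne0$ is isomorphic to
$Z^e\times\Gm$ through $(z,\tau)\mapsto(\tau\cdot z,\tau)$.

To describe the fiber $\CZ_0$ over $\tau=0$, put
$$
z'=z_0+\ldots+z_kt^k,\qquad z''=z_k+z_{k+1}t+\ldots+z_et^{e-k}.
$$
Then $F^0_{i,b}(z)=F_{i,b}(z')$ for $b<d_ik$, and
$F^0_{i,b}(z)=F_{i,b-d_ik}(z'')$ for $b\geq d_ik$. Thus $\CZ_0$ is cut out in
$V_{k-1}\times Z^{e-k}$ by the $Dk$ equations $F_{i,b}(z')=0$, $b<d_ik$.

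Suppose that $\partial_x$ is surjective. By the Jacobian criterion,
$\CZ_0\to Z^{e-k}$ is smooth at $x$ of relative dimension $(n-D)k$. Since
$Z^{e-k}$ is good, (T2) shows that $\CZ_0$ is good at $x$. Hence $\CZ$ is good at
$(x,0)$. Now $\tau\cdot x=x$, because $x\in V_k$. So $\CZ$ contains the line
$\{x\}\times\BA^1$, and is good at $(x,\tau)$ for some $\tau\ne0$. By (T2), $Z^e$
is good at $x$, a contradiction.
\end{proof}

\subsection{Loop rotations}
The next lemma lowers the degree without loss of dimension.

\begin{Lem}\label{rot}
Let $0\leq j<k\leq e$ and $p\in\BC$. Let $M\subset B_k$ be a closed cone with no
nonzero element divisible by $(t-p)^{j+1}$. Then $\dim M\leq b_j$.
\end{Lem}

\begin{proof}
After a translation we may assume $p=0$. Take the closure in $V_k\times\BA^1$ of
the set of pairs $(x(\lambda t),\lambda)$ with $x\in M$, $\lambda\ne0$. Let $M_0$
be its fiber over $\lambda=0$. Every component of the closure contains $(0,0)$,
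so $\dim M_0\geq\dim M$. Also $M_0\subset B_k$. It remains to show that
$M_0\subset V_j$.

Write $x=x_{\leq j}+x_{>j}$ with $x_{\leq j}\in V_j$ and $x_{>j}$ divisible by
$t^{j+1}$. Use the maximum norm on coefficients. By assumption $x_{\leq j}$ does
not vanish on the unit sphere of $M$. Hence there is $C$ with
$\|x\|\leq C\|x_{\leq j}\|$ on $M$. For $z=x(\lambda t)$ with $|\lambda|\leq1$ we
get
$$
\|z_{>j}\|\leq|\lambda|^{j+1}\|x\|\leq C|\lambda|^{j+1}\|x_{\leq j}\|
\leq C|\lambda|\,\|z_{\leq j}\| .
$$
The Zariski closure of a constructible set is its classical closure. So
$z_{>j}=0$ on $M_0$.
\end{proof}

\subsection{Moving covectors}
By Lemma~\ref{crit}, the following statement says that a covector which moves in
a large family cannot obstruct a quasimap with a large defect at a general point.

\begin{Prop}\label{moving}
Let $1\leq m\leq k$, and let $\CA\subset A^\delta$ be an irreducible closed
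subvariety with $\dim\CA>D_\delta(m-1)$. Then for general
$(\beta,p)\in\CA\times\BA^1$, the function $P_{m-1}^{\beta,p}$ has no critical
point in $Z^{m-1}\setminus\{0\}$.
\end{Prop}

\begin{proof}
In this proof $i$ runs over the indices with $d_i=\delta$. For $0\leq l<m$
consider the morphism
$$
\pi_l\colon(\beta,p)\mapsto\bigl(p,\ (\beta_{i,b}(p))_{b\leq\delta l}\bigr)
$$
on $\CA\times\BA^1$. Let $Y_l$ be the closure of its image. Define $Y'_l$ in the
same way, using only the coordinates with $b<\delta l$.

\smallskip
{\em Step 1: $\dim Y_l>\dim Y'_l$.} Let $K=\BC(\CA)(p)$, with the derivation
$\partial=\partial/\partial p$. The $\beta_{i,b}=\beta_{i,b}(p)$ generate $K$
over $\BC(p)$, and
\begin{equation}\label{der}
\partial\beta_{i,b}=-(\delta k-1-b)\,\beta_{i,b+1},\qquad 0\leq b<\delta k-1 .
\end{equation}
Let $K'$ be the algebraic closure in $K$ of the subfield $\BC(Y'_l)$. Suppose
that $\dim Y_l=\dim Y'_l$. Then all $\beta_{i,\delta l}$ lie in $K'$.
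By~\eqref{der}, $\partial$ maps the generators of $\BC(Y'_l)$ into $K'$. Since
the characteristic is zero, it follows that $\partial K'\subset K'$.
Applying~\eqref{der} repeatedly, we find that $K'$ contains all $\beta_{i,b}$. So
$K'=K$. But $\BC(Y'_l)$ is generated over $\BC(p)$ by $D_\delta l$ elements.
Hence $\dim\CA\leq D_\delta l\leq D_\delta(m-1)$, a contradiction.

\smallskip
{\em Step 2.} Let $\CD_l$ be the set of tuples $(\gamma_{i,b})_{b\leq\delta l}$
such that $\sum\gamma_{i,b}F_{i,b}$ has a critical point in $Z^l\setminus\{0\}$.
This function is homogeneous and $\QM^l$ is projective, so $\CD_l$ is closed. We
prove by induction on $l$ that $Y_l\not\subset\BA^1\times\CD_l$. The case $l=m-1$
is the proposition.

Suppose that $Y_l\subset\BA^1\times\CD_l$. Choose $(\beta,p)$; if $l\geq1$,
choose it so that $\pi_{l-1}(\beta,p)\notin\BA^1\times\CD_{l-1}$. By Step~1, the
fiber of $Y_l\to Y'_l$ through $\pi_l(\beta,p)$ is an affine variety of positive
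dimension. It is therefore unbounded. So there are vectors
$\gamma^{(\nu)}=(\gamma^{(\nu)}_i)$ tending to infinity, such that each function
$$
\sum_i\gamma^{(\nu)}_if_i(y_l)+P'(y),\qquad
P'=\sum_i\sum_{b<\delta l}\beta_{i,b}(p)F_{i,b},
$$
has a critical point $y^{(\nu)}\in Z^l$ of norm $1$. Passing to a subsequence,
we may assume that $y^{(\nu)}\to y\ne0$ and
$\gamma^{(\nu)}/\|\gamma^{(\nu)}\|\to\gamma\ne0$.

Divide the derivative with respect to $y_l$ by $\|\gamma^{(\nu)}\|$ and pass to
the limit. This gives $\sum_i\gamma_i\,df_i(y_l)=0$. Since $y_l\in\hX$,
smoothness of $X$ forces $y_l=0$. For $l=0$ this is already a contradiction.

For $l\geq1$ we get $y\in Z^{l-1}\setminus\{0\}$. The derivatives with respect to
$y_0,\ldots,y_{l-1}$ do not involve $\gamma^{(\nu)}$. So $y$ is a critical point
of $P'|_{V_{l-1}}=P_{l-1}^{\beta,p}$. This contradicts the choice of $(\beta,p)$.
\end{proof}

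\subsection{An upper bound for the bad locus}
We now combine the preceding three steps.

\begin{Prop}\label{upper}
For every $1\leq k\leq e$ there is $1\leq m\leq k$ such that
$$
b_k\leq b_{k-m}+D'm-1 .
$$
\end{Prop}

If all $d_i$ are equal, the proof amounts to fixing one general covector. The
subspaces $L^\eps$ with $\eps\ne\delta$ below are only needed for unequal degrees.

\begin{proof}
Let $M$ be an irreducible component of $B_k$ of dimension $b_k$. Let
$M^\circ\subset M$ be the open subset where the rank of $\partial_x$ is maximal.
The pairs $(x,\alpha)\in M^\circ\times A$ with $\alpha\circ\partial_x=0$ form a
vector bundle over $M^\circ$. It has positive rank by Lemma~\ref{nonfree}. Let
$\Gamma\subset M\times A$ be its closure. Then $\Gamma$ is irreducible,
$\dim\Gamma\geq b_k+1$, and $\alpha\circ\partial_x=0$ on $\Gamma$. Moreover,
$\Gamma$ is stable under the action of $(\lambda,\mu)\in\Gm^2$ given by
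\begin{equation}\label{action}
x\mapsto\lambda x,\qquad\alpha^\eps\mapsto\mu\lambda^{-\eps}\alpha^\eps .
\end{equation}

For each degree $\eps$ consider the closed cone
$\CA^\eps=\{\beta\in A^\eps:(0,\beta)\in\Gamma\}$. Take $\mu=\lambda^\eps$
in~\eqref{action}, and let $\lambda$ tend to $0$ or to $\infty$. We obtain, for
$(x,\alpha)\in\Gamma$:
\begin{enumerate}
\item[a)] if $\alpha^\eta=0$ for all $\eta>\eps$, then $\alpha^\eps\in\CA^\eps$;
\item[b)] if $x=0$ and $\alpha^\eta=0$ for all $\eta<\eps$, then
$\alpha^\eps\in\CA^\eps$.
\end{enumerate}
By a), some $\CA^\eps$ is nonzero. Let $m$ be the smallest integer such that
$\dim\CA^\eps\leq D_\eps m$ for all $\eps$. Then $1\leq m\leq k$. Choose $\delta$
with $\dim\CA^\delta>D_\delta(m-1)$. Proposition~\ref{moving}, applied to a
component of $\CA^\delta$ of maximal dimension, gives $\beta\in\CA^\delta$ and
$p\in\BC$ such that
\begin{equation}\label{nocrit}
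P_{m-1}^{\beta,p}\text{ has no critical point in }Z^{m-1}\setminus\{0\}.
\end{equation}

Choose subspaces $L^\eps\subset A^\eps$ as follows.
\begin{itemize}
\item For $\eps>\delta$, take a linear subspace of codimension at most $D_\eps m$
with $L^\eps\cap\CA^\eps=\{0\}$.
\item For $\eps=\delta$, take an affine subspace through $\beta$ of codimension
at most $D_\delta m$, with $L^\delta\cap\CA^\delta$ finite.
\item For $\eps<\delta$, first impose $\alpha_{i,b}(p)=0$ for $d_i=\eps$ and
$b\leq\eps(m-1)$. These are at most $D_\eps m$ conditions. Then impose at most
$D_\eps m$ further linear conditions, so that $L^\eps\cap\CA^\eps=\{0\}$.
\end{itemize}
The sum of the codimensions is at most $D'm$. Let $\Gamma'$ be an irreducible
component of $\Gamma\cap(V_k\times\prod L^\eps)$ passing through $(0,\beta)$.
Then
$$
\dim\Gamma'\geq b_k+1-D'm .
$$

By a) and descending induction, $\alpha^\eps=0$ on $\Gamma'$ for $\eps>\delta$.
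By a) again, $\alpha^\delta$ takes finitely many values on $\Gamma'$. So
$\alpha^\delta=\beta$ there. The subgroup $\mu=\lambda^\delta$ preserves
$\Gamma'$. It acts with positive weights on $x$ and on the $\alpha^\eps$ with
$\eps<\delta$. By b) and ascending induction, $(0,\beta)$ is the only point of
$\Gamma'$ with $x=0$. By the graded Nakayama lemma, the projection
$\Gamma'\to V_k$ is finite. Its image is a closed cone $M'\subset B_k$ with
$\dim M'=\dim\Gamma'$.

For $(x,\alpha)\in\Gamma'$ we have $P_{m-1}^{\alpha,p}=P_{m-1}^{\beta,p}$, by the
choice of the $L^\eps$. So Lemma~\ref{crit} and~\eqref{nocrit} show that no
nonzero element of $M'$ is divisible by $(t-p)^{k-m+1}$. By Lemma~\ref{rot},
$\dim M'\leq b_{k-m}$, which is the required inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{main} and Corollary~\ref{mor}}\label{end}
Assume~\eqref{range}. We show by induction that every $Z^e$ is good. The bad
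locus of $Z^0=\hX$ is contained in $\{0\}$, and $\iota_0=n-D\geq2$. So it is
empty by Lemma~\ref{lower}.

Suppose that $e\geq1$ is the first degree for which $Z^e$ is not good. We have
$b_0\leq\dim\hX=n-c$. Iterating Proposition~\ref{upper} and using
Lemma~\ref{lower}, we get
$$
(n-E)e+n-D-1\ \leq\ b_e\ \leq\ n-c+D'e-1 .
$$
Thus $(n-E-D')e\leq D-c$. But the left hand side is at least $D$
by~\eqref{range}, a contradiction.

So $Z^e$ is a terminal complete intersection. It is normal and connected, hence
integral. By (T2), $\QM^e$ is terminal. Its canonical bundle is $\CO(-\iota_e)$
with $\iota_e>0$. This proves the theorem.

A quasimap with a defect is the product of a binary linear form and a quasimap of
degree $e-1$. Such quasimaps have codimension at least $n-D-1>0$. Hence
$\Mor^e(\BP^1,X)$ is open and dense in $\QM^e$. It is a $PGL_2$-torsor over
$\mathcal M_{0,0}(X,e)$, and the corollary follows from (T2). \qed

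\section{Jet schemes and Borel--Weil--Bott}\label{appl}

\subsection{Affine complete intersections}
Let $g_1,\ldots,g_c$ be polynomials on $U$ of degrees $d_i\geq2$, with leading
forms $f_i$. For the next theorem only, we make no smoothness assumption. Let $s$
be the dimension of the cone
$$
\Sigma=\{u\in U:\ f_1(u)=\ldots=f_c(u)=0,\ \ df_1\wedge\ldots\wedge df_c=0
\text{ at }u\}.
$$

\begin{Thm}\label{affine}
Suppose that $n-s\geq E+D+D'$. Then for every $e\geq0$:

a) The morphism $V_e\to\bigoplus_i\BC[t]_{\leq d_ie}$,
$x\mapsto(g_i(x(t)))_i$, is flat with terminal fibers.

b) The scheme of $e$-jets of $\{g_1=\ldots=g_c=0\}$ is a terminal complete
intersection.
\end{Thm}

\begin{proof}
Let $U'\subset U$ be a general linear subspace of codimension $s$. Then
$U'\cap\Sigma=\{0\}$. By Bertini's theorem, the $f_i$ define a smooth complete
intersection $X'\subset\BP(U')$. It satisfies~\eqref{range}.

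Let $G_{i,b}(x)$ be the coefficient of $t^b$ in $g_i(x(t))$. Its part of degree
$d_i$ is $F_{i,b}$. Take any set $S$ of pairs $(i,b)$ with $b\leq d_ie$, and any
constants $\gamma_{i,b}$. The forms
$$
\tau^{d_i}\bigl(G_{i,b}(x/\tau)-\gamma_{i,b}\bigr),\qquad(i,b)\in S,
$$
define a cone $\CZ\subset V_e\times\BA^1$. Add the equation $\tau=0$, the
equations $F_{i,b}=0$ for the remaining pairs, and the linear equations
expressing $x_a\in U'$. The result is the scheme $Z^e$ of $X'$, which is good.
Hence $\CZ$ is good at the origin, and so everywhere.

The part $\tau\ne0$ of $\CZ$ is the product of $\Gm$ with the scheme
$\{G_{i,b}=\gamma_{i,b},\ (i,b)\in S\}$. So this scheme is good. Taking all pairs
gives a), since a morphism of smooth varieties whose fibers have the expected
dimension is flat. Taking the pairs with $b\leq e$ and $\gamma=0$ gives b).
\end{proof}

\subsection{Characters}\label{char}
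We return to a smooth $X$. For $y\in\hX\setminus\{0\}$, the analogue of the
zastava space is the space of based quasimaps
$$
Z^e_y=\{x\in Z^e:\ x_e=y\}.
$$
It is cut out in $V_{e-1}$ by the $De$ equations $F_{i,b}=0$, $b<d_ie$. Give the
coordinates of $x_a$ the degree $e-a$. Then $F_{i,b}$ is homogeneous of degree
$d_ie-b$. On $\QM^e$ we normalize the loop rotations so that the coordinates of
$x_a$ have weight $q^a$. Put $(q)_r=\prod_{j=1}^r(1-q^j)$.

\begin{Cor}\label{bwb}
Assume~\eqref{range}.

a) Let $\pi\colon Q\to\QM^e$ be a resolution, equivariant for loop rotations.
Then $H^{>0}(Q,\pi^*\CO(k))=0$ for $k\geq0$, and
$$
\sum_{k\geq0}z^k\operatorname{ch}H^0(Q,\pi^*\CO(k))=
\frac{\prod_i\prod_{b=0}^{d_ie}(1-q^bz^{d_i})}{\prod_{a=0}^e(1-q^az)^n}.
$$

b) For general $y$, the scheme $Z^e_y$ is a terminal complete intersection. The
structure sheaf of any equivariant resolution of $Z^e_y$ has no higher
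cohomology, and its sections have character $\prod_i(q)_{d_ie}\big/(q)_e^n$.
\end{Cor}

\begin{proof}
By Theorem~\ref{main}, (T3) and (T5), both $\QM^e$ and $Z^e_y$ are complete
intersections with rational singularities. So the cohomology can be computed on
them. For $\QM^e$ the higher cohomology vanishes because $\iota_e>0$, and $Z^e_y$
is affine. The characters are given by the Koszul complex.
\end{proof}

The products themselves only reflect the complete intersection property. The
content of the corollary is that smooth models compute them, with no virtual
correction. The character in b) is the rank of the degree $e$ coefficient of the
$q$-hypergeometric series of~\cite{gt}. As $e\to\infty$, the series in a) tends to
the character $\Psi(z)$ of the ring of functions on the arc space of $\hX$. It
satisfies
$$
(1-z)^n\,\Psi(z)=\prod_i\prod_{b=0}^{d_i-1}(1-q^bz^{d_i})\cdot\Psi(qz),
$$
which takes the place of the $q$-Toda equation of~\cite{bf12,bf14}.

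\section{Necessity of the quadratic bound}

\subsection{Quasimaps}
When $n<E$, we have $\iota_e\leq0$ for all large $e$. This obstructs rationality
for every $X$.

\begin{Prop}\label{sharp}
Suppose that $D<n<E$, $e\geq1$ and $\iota_e\leq0$. Then $\QM^e$ is not a scheme
of the expected dimension with rational singularities.
\end{Prop}

\begin{proof}
Suppose that it is. Then $Z^e\setminus\{0\}$ is a local complete intersection
with canonical singularities. For general $y\in\hX$, the fiber $Z^e_y$ contains
$yt^e$. It has dimension $(n-D)e>0$, and it has rational singularities by (T3)
and (T5). By Section~\ref{char} it is a positively graded complete intersection,
with $a$-invariant
$$
\sum_i\frac{d_ie(d_ie+1)}2-n\,\frac{e(e+1)}2=-\frac{e\,\iota_e}2\geq0 .
$$
But a positively graded ring of positive dimension with rational singularities
has negative $a$-invariant~\cite{fl}.
\end{proof}

\subsection{Maps}
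The leading term $d^2$ is needed even if we discard all quasimaps with a defect.
For $d\geq3$ and $n\geq5$ consider the smooth hypersurface $X$ given by
$$
f=u_1^{d-1}v_1+v_1^d+u_2^{d-1}v_2+v_2^d+w_1^d+\ldots+w_{n-4}^d .
$$

\begin{Prop}\label{sharpmor}
If $n<d^2-2d+4$ and $e$ is large, then $\Mor^e(\BP^1,X)$ is not a scheme of the
expected dimension with rational singularities.
\end{Prop}

\begin{proof}
Suppose that it is, and let $Z^\circ\subset Z^e$ be its preimage. By
Musta\c{t}\u{a}'s theorem~\cite[Theorem~0.1]{mu}, the jet schemes of a local
complete intersection variety with rational singularities are irreducible, and so
have the expected dimension. Hence the scheme of $(d-1)$-jets of $Z^\circ$ has
codimension $d(de+1)$ in $V_e\otimes\BC[\sigma]/(\sigma^d)$.

On the other hand, consider the jets such that $v_1=v_2=0$, all $w_j$ are
divisible by $\sigma$, and $(u_1,u_2)$ modulo $\sigma$ defines a degree $e$ map
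$\BP^1\to\BP^1$. They are jets of $Z^\circ$. They form a set of codimension
$(e+1)(2d+n-4)$, which is less than $d(de+1)$ for large $e$.
\end{proof}

\end{document}
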